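# Harmonic quasi-isometries in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Schoen–Li–Wang conjecture for universal covers of closed nonpositively curved manifolds. If there is no Euclidean de Rham factor, every quasi-isometry lies at finite distance from a unique harmonic map, and the heat flow converges to it uniformly. If there is a Euclidean factor, existence fails. The proof combines the Ptolemy estimate of Riestenberg and Smillie with the superlinear divergence of two independent Brownian paths.

## 1. Introduction

A map $f$ is *$L$-coarse Lipschitz* if $d(fx,fx')\le L\,d(x,x')+L$. It is an *$L$-quasi-isometric embedding* if also $d(fx,fx')\ge L^{-1}d(x,x')-L$. It is an *$L$-quasi-isometry* if moreover its image is $L$-dense. We write $d(f,h)=\sup_x d(f(x),h(x))$. Manifolds are connected and of positive dimension.

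Let $M,N$ be closed Riemannian manifolds with universal covers $X,Y$, and let $N$ be nonpositively curved. By Eells–Sampson [ES], every continuous *equivariant* map $X\to Y$ is at finite distance from a harmonic map. The Schoen–Li–Wang conjecture [LW] asserts that equivariance is unnecessary for quasi-isometries of a rank one symmetric space. We answer the corresponding question in nonpositive curvature.

> **Problem.** Is every quasi-isometry between universal covers of closed nonpositively curved manifolds at finite distance from a unique harmonic map?

### Previous results

- The Schoen–Li–Wang conjecture was proved by Markovic [Ma], Lemm–Markovic [LM] and Benoist–Hulin [BH1]. Lemm and Markovic proved convergence of the heat flow on $\mathbb H^n$, $n\ge3$, from a specially constructed initial map.
- Benoist and Hulin [BH2] treated quasi-isometric and coarse embeddings between Hadamard manifolds of pinched negative curvature. They later allowed convex cocompact quotients as domains [BH3].
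- Sidler and Wenger [SW] proved existence for quasi-isometric embeddings of pinched Hadamard manifolds into proper Gromov hyperbolic CAT(0) spaces.
- Quasi-isometries between irreducible symmetric spaces of higher rank are close to homotheties, by Kleiner–Leeb [KL].
- Riestenberg and Smillie [RS] gave a sufficient condition, *stability*, valid for all proper CAT(0) targets. They verified it for certain maps to symmetric spaces, which are either equivariant or defined on a rank one symmetric space.
- Uniqueness was known for negatively curved targets [LW, BH2] and for stable maps to symmetric spaces [RS].

These results leave open the non-symmetric irreducible manifolds that contain flats. Examples are the nonpositively curved graph 3-manifolds, whose universal covers are all quasi-isometric to one another [BN].

### New results

**Theorem A.** *Let $M$ be a closed manifold that admits a metric of nonpositive curvature, and give $M$ an arbitrary Riemannian metric. Let $N$ be closed and nonpositively curved. Suppose that the universal covers $X$ and $Y$ are quasi-isometric.*

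1. *Suppose $\pi_1M$ has no nontrivial abelian normal subgroup. Then every $L$-quasi-isometry $f:X\to Y$ is at finite distance from exactly one harmonic map $h$, and $d(f,h)\le C(M,N,L)$. If $f$ is smooth with bounded differential, the harmonic map heat flow starting at $f$ converges to $h$ uniformly on $X$.*
2. *Otherwise, some quasi-isometry $X\to Y$ is at infinite distance from every harmonic map.*

By Eberlein [E2], the hypothesis in (1) says that the universal cover of a nonpositively curved metric on $M$ has no Euclidean de Rham factor. So Theorem A answers the Problem completely.

The main step needs no curvature assumption on the domain and no symmetry of the target. For singular targets, "harmonic" is meant in the sense of Korevaar–Schoen.

**Theorem B.** *Let $X$ be a regular cover of a closed Riemannian manifold, with acylindrically hyperbolic deck group. Every $L$-quasi-isometry from $X$ to a proper CAT(0) space is within distance $C(X,L)$ of a harmonic map.*

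For hyperbolic targets we can also dispense with the group.

**Theorem C.** *Let $X$ be a complete Riemannian manifold with Ricci curvature bounded below, with volumes of unit balls bounded away from zero, and with bottom of the spectrum $\lambda_0>0$. Let $Y$ be a proper Gromov hyperbolic CAT(0) space. Let $f:X\to Y$ be Borel and coarse Lipschitz, and suppose that for some $A>0$,*
$$\operatorname{vol}f^{-1}(B(y,R))\le Ae^{AR}\qquad\text{for all }y\in Y,\ R>0 .$$
*Then $f$ is at finite distance from a harmonic map.*

The volume condition holds for all quasi-isometric embeddings, and for all coarse embeddings into pinched Hadamard manifolds. Theorem C therefore contains the existence theorems for such maps in [BH2] and [SW]. It replaces negative curvature and simple connectivity of the domain by a spectral gap.

Section 8 shows that Theorem A fails if $Y$ is only assumed to be homogeneous without Euclidean factor. It also fails for quasi-isometric embeddings, even between symmetric spaces of equal rank.

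### Method

The analytic input is the idea of [RS]: at a point where $d(f,h)$ is maximal, Ptolemy's inequality turns a strict mean value inequality for the functions $d(y,f(\cdot))$ into a bound on $d(f,h)$.

We obtain that mean value inequality without a boundary map. If it failed, the images of two independent Brownian particles would, with definite probability, both be close to the direction of $y$. The two particles could then be joined by a path of linear length avoiding a linear-size ball about their starting point. This last property is invariant under quasi-isometry, so it can be excluded in the domain.

Uniqueness comes from a degree argument, which replaces the real analyticity used in [RS].

## 2. The Ptolemy estimate

Let $X$ be complete and noncompact, with Ricci curvature bounded below. Let $\omega_t$ be Brownian motion with generator $\Delta$, let $p_t$ be the heat kernel, and put $S_t=\sup_{s\le t}d(\omega_0,\omega_s)$. We use three standard facts.

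- **(H1)** $\mathbb E_xS_t^2\le Ct^2$ for $t\ge1$. This follows from Laplacian comparison and the Markov property.
- **(H2)** $p_1(x,z)\le C(R)\,p_2(x',z)$ for all $z$, whenever $d(x,x')\le R$ [LY].
- **(H3)** If $X$ is a regular cover of a closed manifold, then $\mathbb P_x(\omega_1\in B(z,1))\ge\alpha(R)>0$ whenever $d(x,z)\le R$.

**Theorem 2.1** (Riestenberg–Smillie). *Let $Y$ be a proper CAT(0) space and $f:X\to Y$ a Borel $L$-coarse Lipschitz map. Suppose that for some $t\ge1$,*
$$\mathbb E_x\,d(y,f(\omega_t))\ge d(y,f(x))+2\qquad\text{for all }x\in X,\ y\in Y.\tag{1}$$
*Then there is a harmonic map $h$ with $d(f,h)\le C(X,L,t)$.*

Let $\tau$ be the minimum of $t$ and the exit time from $B(x,r)$. Replacing $t$ by $\tau$ changes the left side of (1) by at most $L\,\mathbb E_x[(2S_t+1)\mathbf 1_{S_t\ge r}]$. So by (H1) there is $r=r(X,L,t)$ with
$$\mathbb E_x\,d(y,f(\omega_\tau))\ge d(y,f(x))+1 .\tag{2}$$
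This gives "stability at scale $r$", and Theorem 2.1 is then the theorem of [RS, §4.3]. We include their argument in the case needed for Theorem A.

*Proof when $X$ is a regular cover of a closed manifold, $Y$ is a Hadamard manifold and $f$ is smooth.*

Let $\rho_j$ be the distance to $X\setminus B(x_0,j)$. Choose an open set $\Omega_j$ with smooth boundary such that $\{\rho_j\ge2\}\subset\Omega_j\subset\{\rho_j>1\}$. Each point of $\partial\Omega_j$ is within distance $2$ of the centre of a unit ball disjoint from $\Omega_j$.

Let $h$ be the harmonic map on $\Omega_j$ with boundary values $f$ [Ha]. Suppose $d(f(\cdot),h(\cdot))$ attains its maximum $D$ at $x$. It suffices to bound $D$ independently of $j$, since interior estimates then give a convergent subsequence. Assume $D\ge1$, and put $p=f(x)$, $q=h(x)$. The function $d(p,h(\cdot))$ is subharmonic.

*Case 1: $d(x,\partial\Omega_j)\le r+2$.* By (H3), the exit time $\sigma$ from $\Omega_j$ satisfies $\mathbb P_x(\sigma\le1)\ge\alpha(r+4)=:\alpha$. Hence
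$$D\le\mathbb E_x\,d(p,h(\omega_{\sigma\wedge1}))\le L\,\mathbb E_x(S_1+1)+(1-\alpha)D,$$
which bounds $D$.

*Case 2: $d(x,\partial\Omega_j)>r+2$.* On $B(x,r+2)$, the function $v=d(p,h(\cdot))^2$ satisfies
$$\Delta v\ge2|dh|^2,\qquad v\le(D+L(r+3))^2,\qquad v(x)=D^2.$$
Let $G$ be the Green function of this ball with pole $x$. Then
$$2\int G\,|dh|^2\le\sup v-v(x)\le CD .$$
By cocompactness, $G$ has a uniform positive lower bound on $B(x,r+1)$. The Bochner inequality $\Delta|dh|^2\ge-C|dh|^2$ and the mean value inequality now give $|dh|\le C\sqrt D$ on $B(x,r)$.

For $z\in\overline B(x,r)$, put
$$P=d(q,f(z)),\quad P'=d(p,h(z)),\quad E=d(p,f(z)),\quad E'=d(q,h(z)).$$
Then $E\le C$ and $E'\le C\sqrt D$. Since $d(f(z),h(z))\le D$, Ptolemy's inequality for CAT(0) spaces gives $PP'\le D^2+EE'$. Also $|P-D|\le E$ and $|P'-D|\le E'$. Therefore
$$(P-D)+(P'-D)=\frac{PP'-D^2-(P-D)(P'-D)}{D}\le\frac{2EE'}D\le\frac C{\sqrt D}.$$
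Take $z=\omega_\tau$ and average. The mean of $P-D$ is at least $1$ by (2), and the mean of $P'-D$ is nonnegative by subharmonicity. So $D\le C^2$. ∎

## 3. Divergence of Brownian paths

In Sections 3 and 4, $X$ is a regular cover of a closed Riemannian manifold, with deck group $\Lambda$. We write
$$(a|b)_c=\tfrac12\big(d(c,a)+d(c,b)-d(a,b)\big).$$
In any geodesic space, $(a|b)_c\le d(c,[a,b])$. In a hyperbolic space, the two sides differ by a bounded amount.

**Definition.** A geodesic space $W$ with an isometric $\Lambda$-action is *admissible* if there is an equivariant $1$-Lipschitz map $\pi:W\to Z$ with the following two properties.

- $Z$ is a separable geodesic Gromov hyperbolic space, on which $\Lambda$ acts isometrically with two independent loxodromic elements.
- **(S)** For every $R$ there is $T$ such that for every $K$ there is $C$ with the following property. If
$$d(u,u'),\ d(v,v')\le K,\qquad d(\pi u,\pi v),\ d(\pi u',\pi v')\le R,\qquad d(\pi u,\pi u')\ge T,$$
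then $d(u,v)\le C$.

Condition (S) is trivial when $W=Z$ and $\pi$ is the identity. The other example we need is the following.

**Lemma 3.1.** *If $\Gamma$ is an acylindrically hyperbolic quotient of $\Lambda$, then the Cayley graph $W$ of $\Gamma$ for a finite generating set is admissible.*

*Proof.* By [Os, Theorems 1.1 and 1.2], $\Gamma$ has a generating set whose Cayley graph $Z$ is hyperbolic, such that the action has independent loxodromics and is acylindrical. Acylindricity implies that for each $R$ there is $T$ such that, for two points at distance at least $T$, only finitely many elements move both by at most $2R$. Adding finitely many generators preserves these properties. So we may take $\pi$ to be an inclusion of graphs.

It suffices to check (S) on vertices. Put $a=u^{-1}u'$, $b=v^{-1}v'$ and $g=v^{-1}u$. Given $K$, there are finitely many possible pairs $(a,b)$. We have
$$d_Z(g,1)\le R,\qquad d_Z(ga,b)\le R,\qquad d_Z(1,a)\ge T.$$
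If $g_1$ and $g_2$ satisfy these inequalities for the same $(a,b)$, then $g_1^{-1}g_2$ moves both $1$ and $a$ by at most $2R$. So only finitely many $g$ occur, which bounds $d_W(u,v)$. ∎

Fix an admissible $W$. The next lemma is a variant of [MS, Proposition 10.4].

**Lemma 3.2.** *For every $K$ there are $R,C,n_0$ with the following property. Let $n\ge n_0$ be real, and let $\alpha,\beta$ be paths in $W$ from $a$ to $a'$, each of length at most $Kn$. Let $J$ be a subsegment of length $n$ of a geodesic $\sigma$ from $\pi a$ to $\pi a'$. Then there are $u\in\alpha$ and $v\in\beta$ with $d(u,v)\le C$ and $d(\pi u,J)\le R$.*

*Proof.* There is $\kappa=\kappa(Z)$ such that nearest points $\bar z_1,\bar z_2\in\sigma$ to points $z_1,z_2\in Z$ satisfy
$$d(\bar z_1,\bar z_2)\le\max\{\kappa,\ \kappa+d(z_1,z_2)-d(z_1,\sigma)-d(z_2,\sigma)\}\tag{3}$$
[CDP, Chapter 10, Proposition 2.1]. Parametrize $\sigma$ by arclength, with $J=\sigma([s_0,s_0+n])$. Put $\ell=2\kappa+2$, $N=\lfloor n/\ell\rfloor$, and $s_j=s_0+j\ell$ for $0\le j\le N$.

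Subdivide $\alpha$ into at most $Kn+1$ steps of length at most $1$, and project the $\pi$-images of the subdivision points to $\sigma$. By (3), each step moves the projection by at most $\kappa+1$.

Let $u_j$ be the first subdivision point whose projection has parameter at least $s_j$. That parameter is at most $s_j+\kappa+1$. So the projections of $\pi u_j$ and $\pi u_{j+1}$ are more than $\kappa$ apart, and (3) gives $d(\pi u_j,\sigma)\le d(u_j,u_{j+1})$. Define $v_j\in\beta$ in the same way.

For $j<N$, let $e_j$ be the number of steps from $u_j$ to $u_{j+1}$ plus the number from $v_j$ to $v_{j+1}$. Then
$$d(\pi u_j,\sigma(s_j))\le e_j+\ell,\qquad d(\pi v_j,\sigma(s_j))\le e_j+\ell,\qquad\sum_{j<N}e_j\le K_1N,$$
where $K_1=4K\ell+2$.

Put $R=6K_1+\ell$. Let $T$ be given by (S) for $2R$, and choose a positive integer $k$ with $k\ell\ge T+2R$. Take $n_0=2k\ell$, so that $N\ge2k$. Averaging over $0\le j<N-k$ gives an index $j$ with
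$$e_j+e_{j+k}+\frac1k\sum_{i=j}^{j+k-1}e_i\le\frac{3K_1N}{N-k}\le6K_1 .$$

For this index, $\pi u_j$ and $\pi v_j$ lie within $R$ of $\sigma(s_j)$, while $\pi u_{j+k}$ and $\pi v_{j+k}$ lie within $R$ of $\sigma(s_{j+k})$. In particular $d(\pi u_j,\pi u_{j+k})\ge T$. Moreover $d(u_j,u_{j+k})$ and $d(v_j,v_{j+k})$ are at most $6K_1k$. Now (S) bounds $d(u_j,v_j)$. ∎

Fix $o\in W$ and a relatively compact Borel set $\mathcal D$ with $X=\bigsqcup_{\gamma\in\Lambda}\gamma\mathcal D$. Write $[x]=\gamma$ for $x\in\gamma\mathcal D$, and define
$$\varphi:X\to W,\qquad\varphi(x)=[x]\,o .$$
This map is equivariant and coarse Lipschitz.

Let $\nu$ be normalized volume on $\mathcal D$. Let $\omega,\omega'$ be independent Brownian motions with initial law $\nu$, and put $w_n=\varphi(\omega_n)$ and $w_n'=\varphi(\omega'_n)$. Thus $w_0=w_0'=o$.

**Lemma 3.3.** *There is $\lambda>0$ such that almost surely:*

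1. *$\ell_n=\sum_{k<n}d(w_k,w_{k+1})$ satisfies that $\ell_n/n$ has a finite limit;*
2. *$d(\pi o,\pi w_n)/n\to\lambda$;*
3. *$(\pi w_n|\pi w'_n)_{\pi o}/n\to0$.*

*Proof.* The projection of $\omega$ to $X/\Lambda$ is stationary. So the sequence $d(w_k,w_{k+1})$ is stationary, and it is integrable by (H1). Birkhoff's theorem gives (1).

For the rest we use the splitting construction of Athreya–Ney and Nummelin, in the spirit of the Furstenberg–Lyons–Sullivan discretization. Let $P(x,\cdot)$ be the law of $\omega_1$ started at $x$. By compactness and equivariance, there is $\theta\in(0,\frac12]$ with $P(x,\cdot)\ge2\theta\,[x]_*\nu$ for all $x$. Thus
$$P(x,\cdot)=\theta\,[x]_*\nu+(1-\theta)\,Q(x,\cdot),$$
where $Q$ is an equivariant Markov kernel with $\frac12P\le Q\le2P$.

Realize the chain $(\omega_n)$ by tossing independent coins with probability $\theta$ of heads. On heads, draw $\omega_{n+1}$ from $[\omega_n]_*\nu$. On tails, draw it from $Q(\omega_n,\cdot)$. Let $\tau_0=0$, let $\tau_j$ be the time just after the $j$th head, and put $g_j=[\omega_{\tau_j}]$. Then $\tau_j/j\to1/\theta$ almost surely.

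For $j\ge1$ we have $g_j=[\omega_{\tau_j-1}]$, and $g_j^{-1}\omega_{\tau_j}$ has law $\nu$ independently of the earlier history. So the increments $g_{j-1}^{-1}g_j$ are independent and identically distributed. Their law charges every element of $\Lambda$, as one sees from a tail followed by a head. It has finite first moment in $W$: conditionally on the coins each step has bounded expected length, and $\mathbb E\tau_1<\infty$.

By Maher–Tiozzo [MT, Theorems 1.1 and 1.2], for such a random walk $d(\pi o,g_j\pi o)/j$ converges almost surely to a positive constant. Moreover $g_j\pi o$ converges to a point of $\partial Z$ whose law has no atoms. Two independent copies therefore have distinct limits, so their Gromov products are eventually bounded.

Finally, for $\tau_j\le n<\tau_{j+1}$, part (1) gives $d(w_n,g_jo)\le\ell_{\tau_{j+1}}-\ell_{\tau_j}=o(n)$. Parts (2) and (3) follow. ∎

For finitely supported random walks on acylindrically hyperbolic groups, a result like the next one is due to Goldsborough and Sisto [GS].

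**Proposition 3.4.** *Let $K,\varepsilon>0$. Almost surely, for all large $n$, every path in $W$ from $w_n$ to $w'_n$ of length at most $Kn$ meets $B(o,\varepsilon n)$.*

*Proof.* Fix a sample for which Lemma 3.3 holds for both motions. By part (1), $d(o,w_k)=O(k)$ and $d(w_k,w_{k+1})=o(k)$. Together with part (2), this gives a constant $A$, depending on the sample, such that
$$d(o,u)\le A\,\big(d(\pi o,\pi u)+1\big)\tag{4}$$
for every $u$ on one of the segments $[w_k,w_{k+1}]$ or $[w'_k,w'_{k+1}]$.

Let $\alpha$ be the broken geodesic through $w_n,\dots,w_1,o,w'_1,\dots,w'_n$. It has length $O(n)$. Fix $0<\eta<\min(\lambda,\varepsilon/A)$.

By parts (2) and (3), a geodesic $[\pi w_n,\pi w'_n]$ has length $(2\lambda+o(1))n$ and passes within $o(n)$ of $\pi o$. So it contains a segment $J$ of length $\eta n$ lying within $(\eta+o(1))n$ of $\pi o$.

Apply Lemma 3.2 to $\alpha$ and the given path, with $\eta n$ in place of $n$. By (4), the given path contains a point at distance at most $A(\eta+o(1))n+O(1)$ from $o$. This is less than $\varepsilon n$ for large $n$. ∎

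## 4. From divergence to stability

**Proposition 4.1.** *For every $L\ge1$ there is $t_0$ with the following property. If $F:W\to Y$ is an $L$-quasi-isometry to a CAT(0) space and $t\ge t_0$ is an integer, then*
$$\mathbb E_x\,d(y,F\varphi(\omega_t))\ge d(y,F\varphi(x))+\frac{\lambda t}{8L}\qquad\text{for all }x\in X,\ y\in Y .$$

*Proof.* Precomposing $F$ with an element of $\Lambda$ does not change $L$. So we may assume $x\in\mathcal D$. Put $p=F(o)=F\varphi(x)$ and
$$G(w)=2\,(y|Fw)_p=d(y,p)+d(p,Fw)-d(y,Fw).$$
Below, "uniformly" means uniformly in $Y$, $F$, $y$ and $x\in\mathcal D$.

*Step 1: two points with large $G$ are joined by a short detour.* Fix $K,\varepsilon>0$, and let
$$\mathcal B_n=\{w\in\Lambda o:\ d(o,w)\le Kn,\ G(w)\ge\varepsilon n\}.$$
Put $K_1=L(K+1)$ and $R=K_1^2n/\varepsilon$. Let $y'\in[p,y]$ be the point at distance $\min\{R,d(p,y)\}$ from $p$.

Let $w\in\mathcal B_n$ and $a=Fw$, so that $\rho=d(p,a)\le K_1n$. We claim that
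$$(y'|a)_p\ge\varepsilon n/4.\tag{5}$$
This is clear if $y'=y$. Otherwise put $D=d(p,y)$, $s=R/D$ and $b=d(y,a)-D$. Then $|b|\le\rho$ and $b\le\rho-\varepsilon n$. The CAT(0) inequality gives
$$d(y',a)^2\le(1-s)\rho^2+s(D+b)^2-s(1-s)D^2\le R^2+2Rb+\rho^2 .$$
Hence
$$d(y',a)\le R+b+\frac{\rho^2}{2R}\le R+\rho-\frac{\varepsilon n}2,$$
which is (5).

Now let $w,w'\in\mathcal B_n$. The path $[Fw,y']\cup[y',Fw']$ has length at most $2(K_1n+R)$. By (5), it stays at distance at least $\varepsilon n/4$ from $p$.

Subdivide this path into $O(n)$ steps of length at most $1$. For each subdivision point, choose a point of $W$ whose image is within $L$ of it, taking $w$ and $w'$ at the ends. Consecutive chosen points are at most $L(1+3L)$ apart, and each is at distance at least $\varepsilon n/(4L)-2$ from $o$. Join them by geodesics.

For $n\ge n_1(K,L,\varepsilon)$, this gives a path from $w$ to $w'$ that misses $B(o,\varepsilon n/(8L))$ and has length at most $K'n$, where $K'=K'(K,L,\varepsilon)$.

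*Step 2: $G$ is small with high probability.* By independence and Step 1, $\mathbb P_\nu(w_n\in\mathcal B_n)^2$ is at most the probability that $w_n$ and $w'_n$ are joined by such a path. That probability does not involve $F$ or $y$, and it tends to $0$ by Proposition 3.4. Also $\mathbb P_\nu(d(o,w_n)>Kn)\le C/K$ by (H1). Since $K$ is arbitrary,
$$\mathbb P_\nu\big(G(w_n)\ge\varepsilon n\big)\to0\quad\text{uniformly}.$$

*Step 3: the expectation.* Take $\varepsilon=\lambda/(4L)$ and
$$\mathcal E_n=\{w\in\Lambda o:\ G(w)\ge\varepsilon n\ \text{ or }\ d(p,Fw)\le2\varepsilon n\}.$$
We have $d(p,Fw)\ge L^{-1}d(\pi o,\pi w)-L$. So Step 2 and Lemma 3.3(2) give $\mathbb P_\nu(w_n\in\mathcal E_n)\to0$ uniformly. By (H2) and the Markov property,
$$\mathbb P_x\big(\varphi(\omega_{n-1})\in\mathcal E_n\big)\le C\,\mathbb P_\nu(w_n\in\mathcal E_n)\to0\quad\text{uniformly}.$$

Consider the quantity $d(y,Fw)-d(y,p)=d(p,Fw)-G(w)$. Off $\mathcal E_n$ it is at least $\varepsilon n$. It is always at least $-d(p,Fw)$, and for $w=\varphi(\omega_{n-1})$ this lower bound has $L^2$-norm $O(n)$ by (H1). By Cauchy–Schwarz, the expectation of the quantity at $w=\varphi(\omega_{n-1})$ is at least $(\varepsilon-o(1))n$, uniformly. Take $t=n-1$. ∎

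**Corollary 4.2.** *Let $W$ be admissible and $F:W\to Y$ an $L$-quasi-isometry to a proper CAT(0) space. Then $F\circ\varphi$ is within distance $C$ of a harmonic map, where $C$ depends on $F$ and $Y$ only through $L$.*

*Proof.* The map $F\varphi$ is constant on each translate of $\mathcal D$, hence Borel. Apply Proposition 4.1 and Theorem 2.1.

When $Y$ is a Hadamard manifold, the case of Theorem 2.1 proved above suffices. Choose $0\le\chi\in C_c^\infty(X)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. Let $f(x)$ be the centre of mass of $\sum_\gamma\chi(\gamma^{-1}x)\,\delta_{F(\gamma o)}$. Then $f$ is smooth, and $d(f,F\varphi)$ is bounded in terms of $L$. By Proposition 4.1, $f$ satisfies (1) once $t$ is large in terms of $L$. ∎

*Proof of Theorem B.* Let $W$ be the Cayley graph of the deck group for a finite generating set. It is admissible by Lemma 3.1. An orbit map extends to a quasi-isometry $\iota:W\to X$, and $\iota\varphi$ is at finite distance from the identity. Apply Corollary 4.2 to $F=f\circ\iota$. ∎

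## 5. Existence and nonexistence in Theorem A

We use three structure theorems.

**(F1) Products** [KKL]. Let $\mathbb R^m\times\prod_{i=1}^kW_i$ and $\mathbb R^{m'}\times\prod_{i=1}^{k'}Y_i$ be the de Rham decompositions of the universal covers of two closed nonpositively curved manifolds. If $f$ is an $L$-quasi-isometry between them, then $m=m'$ and $k=k'$. After reindexing, there are quasi-isometries $F_i:W_i\to Y_i$ with $d(\mathrm{pr}_i\circ f,\ F_i\circ\mathrm{pr}_i)\le C$. All constants depend only on $L$ and the two spaces.

**(F2) Irreducible factors.** Let $\Lambda$ be the finite index subgroup of the deck group that preserves each factor, and let $\Lambda_i$ be its image in $\operatorname{Isom}(W_i)$. One of the following holds.

- (a) $W_i$ is a symmetric space of rank at least $2$.
- (b) $W_i$ is a symmetric space of rank $1$, and $\Lambda_i$ contains independent loxodromics.
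- (c) $\Lambda_i$ is discrete and cocompact, and has an element with an axis bounding no flat half-plane.

This is a combination of classical results. The group $\Lambda$ satisfies the Chen–Eberlein duality condition, hence so does $\Lambda_i$. If $W_i$ is not symmetric, then $\operatorname{Isom}(W_i)$ is discrete [E1, §4]. It also has rank one, by the rank rigidity theorem of Ballmann, Burns–Spatzier and Eberlein–Heber [Ba, Chapter IV]. In rank one, the duality condition provides independent axial isometries whose axes bound no flat half-plane [Ba, §III.3].

In case (c), $\Lambda_i$ is not virtually cyclic, because $\dim W_i\ge2$. It is therefore acylindrically hyperbolic [Si], [Os, §8].

**(F3) Higher rank** [KL, Theorem 1.1.3]. An $L$-quasi-isometry between irreducible symmetric spaces of noncompact type and rank at least $2$ is within distance $C$ of a homothety. Here $C$ depends only on $L$ and the spaces.

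### Existence in Theorem A(1)

Let $X_0$ be the manifold $X$ with the lift of a nonpositively curved metric on $M$. The identity $X\to X_0$ is bi-Lipschitz. By Eells–Sampson, it is at finite distance from a $\pi_1M$-equivariant harmonic map $\psi:X\to X_0$.

Under the hypothesis of (1), we have $X_0=\prod W_i$, and $Y=\prod Y_i$ by (F1). The components $\psi_i:X\to W_i$ are harmonic and $\Lambda$-equivariant. By (F1), $f$ is within a uniform distance of $(F_i\circ\psi_i)_i$. A map to a product is harmonic when its components are. So it suffices to find a harmonic map uniformly close to each $F_i\circ\psi_i$.

*Case (a).* A factor of type (b) or (c) contains a Morse geodesic, because a rank one axis is contracting [BF, Theorem 5.4]. A factor of type (a) contains none, because every geodesic lies in a flat plane. The existence of a Morse geodesic is a quasi-isometry invariant, so $Y_i$ is also of type (a). By (F3), $F_i$ is uniformly close to a homothety $H_i$, and $H_i\circ\psi_i$ is harmonic.

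*Case (b).* The space $W=W_i$ is admissible for $\Lambda$. The equivariant maps $\psi_i$ and $\varphi$ are at finite distance from each other. Apply Corollary 4.2 to $F_i$.

*Case (c).* Let $W$ be the Cayley graph of $\Lambda_i$ for a finite generating set, which is admissible by Lemma 3.1. Let $\iota:W\to W_i$ be a quasi-isometry extending an orbit map. Then $\iota\varphi$ is at finite distance from $\psi_i$. Apply Corollary 4.2 to $F_i\circ\iota$.

This gives a harmonic map $h$ with $d(f,h)\le C(M,N,L)$. ∎

### Proof of Theorem A(2)

By [E2] and (F1), we have $X_0=\mathbb R\times X'$ and $Y=\mathbb R\times Y'$, and there is a quasi-isometry $F':X'\to Y'$. Define a quasi-isometry by
$$f(s,x')=(2s+|s|,\ F'(x')).$$

Let $\xi$ be the $\mathbb R$-component of $\psi$. It is harmonic on $X$ and at finite distance from $s$. Suppose that $f$ is at finite distance from a harmonic map, with $\mathbb R$-component $u$. Then $u-2\xi$ is harmonic and at finite distance from $|\xi|$.

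By (H1), harmonic functions of linear growth give martingales along Brownian motion. So $\xi(\omega_n)$ is an $L^1$-bounded martingale, and it converges almost surely.

On the other hand, within a uniform distance of every $x$ there is a unit ball on which $\xi\ge\xi(x)+1$. By (H3) and the Markov property, $\xi(\omega_{n+1})\ge\xi(\omega_n)+1$ infinitely often, almost surely. This is a contradiction. ∎

## 6. Uniqueness and the heat flow

**Lemma 6.1.** *Let $h:X\to Y$ be a smooth proper map of nonzero degree between oriented manifolds of the same dimension. Suppose $Y$ is Riemannian and simply connected. If $h^*TY$ has a nonzero parallel section $V$, then $Y$ has a nonzero parallel vector field.*

*Proof.* Let $y$ be a regular value of $h$. Consider the finitely supported signed measure
$$m=\sum_{x\in h^{-1}(y)}\operatorname{sign}(\det dh_x)\,\delta_{V(x)}$$
on $T_yY\setminus\{0\}$. Its total mass is $\deg h\ne0$.

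Let $c:[0,1]\to Y$ be a smooth loop at $y$ transverse to $h$, and let $T_s$ be parallel transport along $c|_{[0,s]}$. The set
$$\Sigma=\{(s,x):c(s)=h(x)\}$$
is a compact oriented $1$-manifold. Its oriented boundary is $\{1\}\times h^{-1}(y)-\{0\}\times h^{-1}(y)$, where points of $h^{-1}(y)$ carry the signs above.

Since $V$ is parallel, the map $(s,x)\mapsto T_s^{-1}V(x)$ is locally constant on $\Sigma$. It therefore pushes $\partial\Sigma$ forward to zero. This says that $(T_1^{-1})_*m=m$.

Transverse loops are $C^1$-dense among smooth loops at $y$. So the holonomy group preserves the nonempty finite set $\operatorname{supp}m$. The holonomy group is connected, since $Y$ is simply connected. It therefore fixes each vector in $\operatorname{supp}m$. ∎

**Proposition 6.2.** *In the setting of Theorem A(1), let $h:X\to Y$ be a harmonic quasi-isometry. Let $(u_t)_{t\ge0}$ solve the harmonic map heat flow, with $d(u_t,h)$ bounded on bounded time intervals. Then $d(u_t,h)\to0$ as $t\to\infty$.*

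*Proof.* We begin with the convexity argument of Hartman and Schoen–Yau, and recentre as in [LW, BH2, RS].

Put $\rho(x,t)=d(h(x),u_t(x))^2$. Let $c:[0,1]\to Y$ be the geodesic from $h(x)$ to $u_t(x)$. For an orthonormal basis $(e_i)$ of $T_xX$, let $J_i$ be the Jacobi field along $c$ with end values $dh(e_i)$ and $du_t(e_i)$. The second variation formula gives
$$(\Delta-\partial_t)\rho\ \ge\ 2\sum_i\int_0^1|J_i'|^2\ \ge\ 0.\tag{6}$$
Since $X$ is stochastically complete, $\sup_x\rho(x,t)$ is nonincreasing in $t$. Suppose its limit $D$ is positive, and choose $t_j\to\infty$ and $x_j$ with $\rho(x_j,t_j)\to D$.

Translate time by $t_j$. Apply deck transformations of $X$ and $Y$ to move $x_j$ and $h(x_j)$ into fixed compact sets. The translated maps and flows are locally uniformly bounded.

Their derivatives are also locally uniformly bounded. Indeed, the inequality $(\Delta-\partial_t)\,d(y,u)^2\ge2|du|^2$ bounds the local energy. Bochner's formula and the parabolic mean value inequality then bound $|du|$, and parabolic regularity bounds the higher derivatives.

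A subsequence therefore converges smoothly to a harmonic quasi-isometry $h^\infty$ and a flow $u^\infty$ defined for all $t\in\mathbb R$. Their squared distance is at most $D$, with equality at some point at time $0$. By the strong maximum principle, it equals $D$ for all $t\le0$.

At time $-1$, (6) now forces $J_i'=0$. Hence
$$V(x)=\exp_{h^\infty(x)}^{-1}u^\infty_{-1}(x)$$
satisfies $\nabla_{e_i}V=J_i'(0)=0$. So $V$ is a nonzero parallel section of $(h^\infty)^*TY$.

A continuous quasi-isometry between the Hadamard manifolds $X_0$ and $Y$ is a proper homotopy equivalence. Indeed, centres of mass give a continuous quasi-inverse, and the geodesic homotopies to the identities have bounded tracks. Thus $\dim X=\dim Y$ and $\deg h^\infty=\pm1$.

By Lemma 6.1 and de Rham's theorem, $Y$ has a Euclidean factor. This contradicts (F1). ∎

*End of the proof of Theorem A.* A harmonic map at finite distance from $h$ is a stationary flow. By Proposition 6.2, it equals $h$.

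Now let $f$ be smooth with bounded differential. By Li–Tam [LT], the heat flow $u_t$ starting at $f$ exists for all time, and $|du_t|$ is bounded on each $X\times[0,T]$.

For fixed $x$, the function $v(z,t)=d(f(x),u_t(z))$ is a subsolution of the heat equation, and it is uniformly Lipschitz in $z$ for $t\le T$. Testing against a cutoff function $\chi$ supported in $B(x,1)$ gives
$$\int\chi\,v(\cdot,t)\le\int\chi\,v(\cdot,0)+C_T.$$
With the Lipschitz bound, this bounds $v(x,t)=d(f(x),u_t(x))$ on $X\times[0,T]$. So Proposition 6.2 applies, and $u_t\to h$ uniformly. ∎

## 7. Proof of Theorem C

The Li–Yau bound [LY] and the lower volume bound give $p_1(x,x)\le C$. By the spectral theorem, $p_t(x,z)\le Ce^{-\lambda_0t}$ for $t\ge1$.

Fix $x\in X$ and $y\in Y$, and start Brownian motion at $x$. Put
$$p=f(x),\qquad y_k=f(\omega_k),\qquad \sigma=[p,y],\qquad c=\lambda_0/(2A).$$
All estimates below are uniform in $x$ and $y$.

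By (H1), each of the events $d(p,y_k)>k^2$ and $d(y_k,y_{k+1})>ck/2$ has probability $O(k^{-2})$. If $d(p,y_k)\le k^2$ and $d(y_k,\sigma)<ck$, then $y_k$ lies in one of $O(k^2)$ fixed balls of radius $ck+1$. By the volume hypothesis, this has probability $O(k^2e^{-\lambda_0k/2})$.

Let $n$ be large and $m=\lceil\sqrt n\,\rceil$. Sum the estimates above over $k\ge m$. Outside an event of probability $O(1/m)$, we have $d(p,y_n)\ge cn$, and every segment $[y_k,y_{k+1}]$ with $k\ge m$ stays at distance at least $cm/2$ from $\sigma$.

By repeated use of thin triangles, $\sigma$ lies within distance $\delta_n=O(\log n)$ of the broken geodesic through $p,y_m,y_{m+1},\dots,y_n,y$. For large $n$ we have $\delta_n<cm/2$. So on the good event, each point of $\sigma$ is within $\delta_n$ of $[p,y_m]$ or of $[y_n,y]$. By connectedness, some point of $\sigma$ is within $\delta_n$ of both. Hence
$$(y|y_n)_p\le d(p,[y_n,y])\le d(p,y_m)+2\delta_n,$$
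and therefore
$$d(y,y_n)-d(y,p)\ge cn-2d(p,y_m)-4\delta_n .$$

We have $\mathbb E\,d(p,y_m)=O(\sqrt n)$. By (H1) and Cauchy–Schwarz, the bad event contributes $O(n/\sqrt m)$ to the expectation. Thus
$$\mathbb E\,d(y,y_n)-d(y,p)\ge(c-o(1))\,n,$$
and Theorem 2.1 applies. ∎

## 8. Two counterexamples

Both examples rest on one observation. Suppose $b:Y\to\mathbb R$ is smooth, convex and Lipschitz, and $\Delta(b\circ f)\le-c<0$. Then no harmonic map $h$ is at finite distance from $f$. Otherwise $b\circ h-b\circ f$ would be bounded with Laplacian at least $c$, which is impossible on a stochastically complete manifold.

**Example 8.1 (a homogeneous target).** On $\mathbb R^4$, consider the metrics
$$g_X=da_1^2+da_2^2+e^{2a_1}dx_1^2+e^{2a_2}dx_2^2,$$
$$g_Y=(da_1-2\,da_2)^2+da_2^2+e^{2a_1}dx_1^2+e^{2a_2}dx_2^2 .$$
Then $X=\mathbb H^2\times\mathbb H^2$. Both metrics are left-invariant on the same solvable group, so the identity $f:X\to Y$ is bi-Lipschitz.

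The space $Y$ is a doubly warped product over a flat plane $\Pi$. Its curvature operator is block diagonal, with blocks

- $0$ on $\Lambda^2\Pi$;
- $-da_i\otimes da_i$ on $\Pi\wedge\partial_{x_i}$;
- $-\langle da_1,da_2\rangle_Y=-2$ on $\partial_{x_1}\wedge\partial_{x_2}$.

So $Y$ is a homogeneous Hadamard manifold with negative Ricci curvature. In particular it has no Euclidean factor.

The function $b=a_1-2a_2$ is $1$-Lipschitz on $Y$, with Hessian $e^{2a_1}dx_1^2\ge0$. But $\Delta_Xb=-1$. Hence $f$ is at infinite distance from every harmonic map.

Thus the compact quotient $N$ in Theorem A cannot be replaced by homogeneity of $Y$. The example also shows that acylindrical hyperbolicity in Theorem B cannot be replaced by nonamenability.

**Example 8.2 (an embedding in equal rank).** Use upper half-plane coordinates $(x_i,y_i)$ on $\mathbb H^2\times\mathbb H^2$, and scale the factors to have curvatures $-3$ and $-1$. Put $d_0=(y_1y_2)^{1/3}$ and $d_i=d_0/y_i$, and define
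$$f=\begin{pmatrix}d_0&x_1d_1&x_2d_2\\0&d_1&0\\0&0&d_2\end{pmatrix}\mathrm{SO}(3)\ \in\ \mathrm{SL}_3(\mathbb R)/\mathrm{SO}(3).$$
This map comes from an injective homomorphism between the Iwasawa groups $AN$ of two semisimple groups of equal rank. It is therefore a quasi-isometric embedding, by Fisher–Whyte [FW, Theorems 1.5 and 1.6].

The function $b(g\,\mathrm{SO}(3))=\log|g^{T}e_3|$ is convex and Lipschitz. We have $b\circ f=\frac13(\log y_1-2\log y_2)$, whose Laplacian is $\frac13(-3+2)<0$. So $f$ is at infinite distance from every harmonic map. The theorem of [BH1] on embeddings therefore does not extend from rank one to equal higher rank.

I do not know whether Theorem A(1) remains true without the assumption that $M$ admits a nonpositively curved metric. Theorem B gives the existence part whenever $\pi_1M$ is acylindrically hyperbolic.
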